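\documentclass[11pt]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newcommand{\eop}{\hfill$\Box$}
\newcommand{\psn}{{\rm psn}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\begin{frontmatter}
\title{On orthogonal double covers by trees and the separation of complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An {\it orthogonal double cover} of $K_n$ by a graph $T$ is a family of $n$ copies of $T$ such that each edge of $K_n$ lies in exactly two copies and any two copies share exactly one edge. Gronau, Mullin and Rosa conjectured in 1997 that such a cover exists for every $n$-vertex tree other than the path with three edges. We prove their conjecture for all sufficiently large $n$, with no restriction on the tree. Thus $n$ copies of any large spanning tree strongly separate the edges of $K_n$. In particular, the path separation number of $K_n$ is exactly $n$ for large $n$.
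\end{abstract}

\begin{keyword}
orthogonal double covers \sep path separation \sep trees \sep graph labelling \sep absorption \sep \MSC[2020]{05C70, 05C78, 05B30}
\end{keyword}
\end{frontmatter}

\section{Introduction}

A family of subgraphs of $G$ {\it strongly separates} $G$ if, for every ordered pair $(e,f)$ of distinct edges, some member contains $e$ but not $f$. It {\it weakly separates} $G$ if for any two edges some member contains exactly one of them. The {\it path separation number} $\psn(G)$ is the least number of paths that strongly separate $G$.

Balogh, Csaba, Martin and Pluh\'ar~\cite{BCMP} conjectured that $\psn(G)=O(n)$ for $n$-vertex graphs, and Falgas-Ravry, Kittipassorn, Kor\'andi, Letzter and Narayanan~\cite{FKKLN} did so for weak separation. Bonamy, Botler, Dross, Naia and Skokan~\cite{BBDNS} proved both conjectures, and the bound has since been lowered to $7.75n$~\cite{CNY}. For complete graphs the bound $2n+4$ of~\cite{BCMP} was improved to $(1+o(1))n$ by Fernandes, Mota and Sanhueza-Matamala~\cite{FMS} and to $n+9$ by Kontogeorgiou and Stein~\cite{KS}. At least $n$ paths are needed~\cite{FMS}.

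As noted in~\cite{FMS}, the exact question is a case of an older problem in design theory. An {\it orthogonal double cover} (ODC) of $K_n$ by $T$ consists of $n$ copies of $T$, called {\it pages}, such that each edge lies in exactly two pages and any two pages share exactly one edge. Different edges then lie in different pairs of pages, so the pages strongly separate $K_n$. See~\cite{survey} for a survey.

Gronau, Mullin and Rosa~\cite{GMR} conjectured that $K_n$ has an ODC by every $n$-vertex tree except the path with three edges. This is known for trees of diameter at most $3$, for comets and for small trees~\cite{GMR,LL}, and for paths of infinitely many orders~\cite{HN}. When $n$ is a power of two, Montgomery, Pokrovskiy and Sudakov~\cite{MPS} proved an approximate version. For the same orders, M\"uyesser and Pokrovskiy~\cite{MP2} proved the conjecture for large trees of bounded degree, apart from some families which include the paths. We prove it for all large trees.

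\begin{thm}\label{thm:main}
There is an $n_0$ such that for every tree $T$ on $n\ge n_0$ vertices, $K_n$ has an orthogonal double cover by $T$.
\end{thm}

Removing one page of an ODC leaves a weakly separating family. With the lower bounds of~\cite{FMS} and~\cite{FKKLN}, the case of paths therefore gives the following.

\begin{cor}
For $n\ge n_0$ we have $\psn(K_n)=n$, and the least number of paths that weakly separate $K_n$ is $n-1$.
\end{cor}

The standard source of ODCs is a labelling, as in~\cite{GMR}. Let $\Gamma$ be an abelian group of order $n$ with at most one element of order two. A {\it pair} with {\it difference} $\pm d$ and {\it shift} $\pm s$ consists of two edges $\{x,x+d\}$ and $\{x+s,x+s+d\}$. A bijection $V(T)\to\Gamma$ is an {\it orthogonal labelling} if the edges of $T$ can be split into pairs so that each $\pm x$ with $2x\ne0$ occurs once as a difference and once as a shift. When $n$ is even, one {\it special edge} stays unpaired, and its difference must have order two.

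\begin{fact}\label{fact:translate}
The $n$ translates of an orthogonally labelled tree form an ODC.
\end{fact}

Indeed, the condition on differences puts each edge in two translates, and the condition on shifts gives any two translates one common edge. The special edge takes care of the element of order two in both statements.

Labellings alone cannot prove Theorem~\ref{thm:main}. Let $n>3$ be prime, and let $T$ be a star with one edge subdivided. If the centre has label $0$ and the far leaf has label $y$, then the subdividing vertex must have label $2y$, and the shift $\pm2y$ occurs twice. We therefore distinguish three ranges for the number of {\it inner} vertices, that is, vertices which are not leaves. The inner vertices form a subtree, the {\it core}.

\begin{thm}\label{thm:bounded}
Fix $m$. For $n$ large, $K_n$ has an ODC by every $n$-vertex tree with at most $m$ inner vertices.
\end{thm}

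\begin{thm}\label{thm:few}
There is an $m_0$ with the following property. Fix $\varepsilon>0$. For $n$ large, $K_n$ has an ODC by every $n$-vertex tree with at least $m_0$ and at most $n^{1-\varepsilon}$ inner vertices.
\end{thm}

\begin{thm}\label{thm:label}
There are $c>0$ and odd primes $\lambda<\mu$ with the following property. Let $\Gamma$ be $\Z_n$ or $\Z_\lambda^a\times\Z_\mu^b$, of sufficiently large order $n$. Then every $n$-vertex tree with at least $n^{1-c}$ inner vertices has an orthogonal labelling by $\Gamma$.
\end{thm}

Taking $m=m_0$ and $\varepsilon=c$, these three theorems give Theorem~\ref{thm:main}. The first two are proved by gluing covers on groups of different orders. The main step there is Lemma~\ref{lem:link}, a recursion which distributes the leaves exactly. Theorem~\ref{thm:few} uses Theorem~\ref{thm:label} for the covers that are glued. Double covers of complete bipartite graphs, which serve as the glue, have been studied in~\cite{EGG}, among other places.

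The proof of Theorem~\ref{thm:label} owes its outline to earlier work. The choice between leaves and bare paths goes back to Krivelevich~\cite{Kr}, and distributive absorption is due to Montgomery~\cite{Mo}. Growing a tree inside random sets, and placing large stars on intervals, come from~\cite{MPS,Ringel}. Finding absorbers as linear patterns in random subsets of a group, and covering an arbitrary set with the help of random ones, follow M\"uyesser and Pokrovskiy~\cite{MP1}.

We make no attempt to estimate $n_0$, so the conjecture remains open for small $n$. Our methods also leave open the corresponding question for general graphs.

\begin{problem}[\cite{BBDNS}]
Is $\psn(G)\le 2n$ for every graph $G$ on $n$ vertices?
\end{problem}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:bounded}}

Let $H,H'$ be finite abelian groups. Let $\fa$ be a multiset of $|H'|$ elements of $H$, and $\fb$ a multiset of $|H|$ elements of $H'$. We call $(\fa,\fb)$ {\it linkable} if there are maps $a:H\times H'\to H$ and $b:H\times H'\to H'$ such that
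\begin{itemize}
\item for each $x$ the values $a(x,\cdot)$ form $\fa$, and for each $y$ the values $b(\cdot,y)$ form $\fb$;
\item the three maps sending $(x,y)$ to $(x+a,y)$, to $(x,y+b)$ and to $(x+a,y+b)$ are bijections of $H\times H'$, where $a=a(x,y)$ and $b=b(x,y)$.
\end{itemize}
This notion is symmetric, and it is unaffected by translating $\fa$ or $\fb$. We shall use two rules.

\begin{itemize}
\item[(R1)] {\it If all elements of $\fb$ are equal, then $(\fa,\fb)$ is linkable.} Take $b$ constant and let $a$ depend only on $y$.
\item[(R2)] {\it Suppose that $\fa$ lies in a subgroup $H_0$ of index $t$, and that $\fb$ splits into $\fb_1,\dots,\fb_t$ with each $(\fa,\fb_i)$ linkable over $H_0,H'$. Then $(\fa,\fb)$ is linkable.} Use the $i$-th pair of maps on the $i$-th coset of $H_0$.
\end{itemize}

\begin{lem}\label{lem:glue}
Let $T$ be a tree on $n=n_1+\dots+n_r$ vertices. For each $i$ let $T_i$ be a subtree containing the core, with an orthogonal labelling by a group $\Gamma_i$ of order $n_i$. Split the leaves outside $T_i$ into sets of sizes $n_j$, $j\ne i$. Let $\fa_{ij}$ be the multiset of labels in $\Gamma_i$ of the parents of the leaves in the $j$-th set. If $(\fa_{ij},\fa_{ji})$ is linkable for all $i<j$, then $K_n$ has an ODC by $T$.
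\end{lem}

\noindent{\it Proof.} Index both the vertices and the pages by the disjoint union of the groups. Page $x\in\Gamma_i$ starts as the translate $T_i+x$. For $x\in\Gamma_i$ and $y\in\Gamma_j$ with $i<j$, add the edge $\{x+a(x,y),\,y+b(x,y)\}$ to pages $x$ and $y$.

By the first two bijections, each page receives each vertex outside its own group once, as a leaf. The parents are those prescribed by the multisets, so each page is a copy of $T$. By the third bijection, each edge between $\Gamma_i$ and $\Gamma_j$ arises from exactly one $(x,y)$. Fact~\ref{fact:translate} deals with edges and pairs of pages inside one group.\eop

\medskip
Now let $T$ have at most $m$ inner vertices, and root it at a vertex adjacent to the most leaves. We claim that there are two subtrees containing the core, of coprime orders bounded in terms of $m$, with orthogonal labellings by cyclic groups. A star with centre $0$ is orthogonally labelled by pairing $\{0,x\}$ with $\{-x,0\}$. So the claim holds if the core has depth at most $1$.

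Otherwise, consider a subtree $F$ containing the root. Call the subtrees of $F$ rooted at its vertices of depth $2$ {\it branches}. List their vertices $w_1,\dots,w_t$ branch by branch, parents before children, and assume that the last branch has at least two vertices. Label the root $0$. Give the vertices of depth $1$ distinct integer labels, all at least $3$, with the largest on the parent of $w_1$. Put $x_0=1$ and give $w_i$ the label
$$x_i=x_{i-1}+(\mbox{label of the parent of }w_i).$$
Let $k=x_t-1$. Then $x_t\equiv x_0$, and all labels of $F$ are distinct modulo $k$.

We check that $x_i+x_j\not\equiv0\pmod k$ for $1\le i,j\le t$. Let $y$ be the first label in the last branch. All labels in that branch are multiples of $y$, and all earlier $x_i$ are at most $y-3$. Also $k\ge2y-1$ and $k\equiv-1\pmod y$. A sum divisible by $k$ would equal $k$ or $2k$. A sum of two earlier labels is smaller than $k$. Any other sum has residue in $[0,y-3]$ modulo $y$, whereas $k$ and $2k$ have residues $y-1$ and $y-2$.

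Give the unused labels of $\Z_k$ to further leaves at the root. The root is now adjacent to every $-x_i$. Pair the edge from $w_i$ to its parent with $\{-x_{i-1},0\}$; this pair has difference $\pm x_{i-1}$ and shift $\pm x_i$. Pair the other edges as in a star. The labelling is orthogonal.

Let $w$ be a deepest core vertex. List it last among the core vertices, and let $x$ be its label. Taking for $F$ the core together with one leaf at $w$ gives $k=2x-1$. If $w$ has depth at least $3$, the core itself can serve as $F$, and it gives the coprime order $x-1$. If $w$ has depth $2$, then $x-1$ is a sum of labels of depth $1$. Multiplying all these labels by $k$ gives a second order which is $1$ modulo $k$. This proves the claim.

Write $n=n_1+\dots+n_r$, where each $n_i$ is one of the two orders, and choose the $T_i$ accordingly. For each $i$, first choose the sets of leaves for those $j$ with $j-i\notin\{1,\dots,\lfloor(r-1)/2\rfloor\}$ modulo $r$. At least $\lfloor (r-1)/2\rfloor$ leaves remain throughout, and $r\to\infty$, so each of these sets can be taken from a single parent. Choose the other sets arbitrarily. For every $i\ne j$ one of $\fa_{ij},\fa_{ji}$ is constant, so (R1) and Lemma~\ref{lem:glue} finish the proof.\eop

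\subsection{Proof of Theorem~\ref{thm:few}}

All groups in this subsection have the form $\Z_\lambda^a\times\Z_\mu^b$, with $\lambda,\mu$ from Theorem~\ref{thm:label}. We use the observation behind Walker's alias method~\cite{Wa}.

\begin{fact}\label{fact:alias}
If $ts$ objects are divided into at most $t$ classes, then they can be split into $t$ sets of size $s$, each meeting at most two classes.
\end{fact}

To see this, allow empty classes so that there are exactly $t$. Take all of a smallest class, fill the set from a largest one, and use induction.

Call a multiset in $H$ {\it $t$-thin} if it has at most two distinct elements or lies in a coset of a subgroup of index at least $t$. Let $H[t]$ be a subgroup whose index is as large as possible subject to being at most $t$. It is trivial or has index greater than $t/\mu$. Two of its cosets lie in one coset of a subgroup at most $\lambda\mu$ times larger. Hence
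\begin{equation}\label{eq:thin}
\mbox{a multiset contained in two cosets of $H[t]$ is $t/(\lambda\mu^2)$-thin.}
\end{equation}

\begin{lem}\label{lem:link}
Let $H,H'$ have exponents $e,e'$. Let $\fa$ be a multiset of $|H'|$ elements of $H$ with all multiplicities divisible by $e'$. Let $\fb$ be a multiset of $|H|$ elements of $H'$ with all multiplicities divisible by $e$. Let $\tau\ge1$ and let $k\ge0$ be an integer. If $|H||H'|<\tau^k$ and $\fa$ is $(\lambda\mu)^{3k}\tau$-thin, then $(\fa,\fb)$ is linkable.
\end{lem}

\noindent{\it Proof.} We use induction on $k$; the case $k=0$ is vacuous. Cut $\fb$ into {\it chunks} of $e$ equal elements. If $\fa$ has at most two distinct elements, then after translation it lies in a subgroup of order $e$. Apply (R2) with the chunks as parts, and then (R1).

Otherwise $\fa$ lies, after translation, in a subgroup of index at least $(\lambda\mu)^{3k}\tau$. Enlarge this subgroup by a factor of at most $\lambda\mu$ to get a subgroup $H_0$ of exponent $e$, and let $t$ be its index. By Fact~\ref{fact:alias} we can split the chunks into multisets $\fb_1,\dots,\fb_t$ of size $|H_0|$, each inside two cosets of $H'[t]$. By (\ref{eq:thin}) each $\fb_i$ is $(\lambda\mu)^{3(k-1)}\tau$-thin. Since $t\ge\tau$, we have $|H_0||H'|<\tau^{k-1}$. The induction hypothesis, with the two sides exchanged, shows that each $(\fa,\fb_i)$ is linkable over $H_0,H'$. Now apply (R2).\eop

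\medskip
Let $T$ have $m$ inner vertices, where $m_0\le m\le n^{1-\varepsilon}$. Put $K=(\lambda+2)m$ and let $\lambda^A$ be the least power of $\lambda$ that is at least $K$. For each $0\le a<A$ there is a number $\lambda^a\mu^b$ in $[K,\mu K]$. Subtracting fewer than $\lambda$ copies of each from $n$, for $a=0,1,\dots$ in turn, leaves a multiple of $\lambda^A$. Thus $n=n_1+\dots+n_r$ with all $n_i\in[K,\mu K]$, where $n_i=\lambda^A$ apart from $O(\log n)$ {\it exceptional} indices. Note that $r=\Omega(n^\varepsilon)$. Let $\Gamma_i$ be our group of order $n_i$.

Let $w$ be a vertex adjacent to the most leaves; it has at least $n^\varepsilon-1$ of them. For each $i$ choose a subtree $T_i$ of order $n_i$ containing the core such that
\begin{itemize}
\item every parent of a leaf keeps at least one leaf;
\item every vertex other than $w$ loses a multiple of $\lambda$ leaves;
\item $w$ loses at least $\log^2n$ leaves.
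\end{itemize}
To do so, start with between $1$ and $\lambda$ leaves at each parent. Add leaves $\lambda$ at a time at a single parent, sparing $\log^2n+\lambda$ leaves at $w$, and finish with fewer than $\lambda$ leaves at $w$. The tree $T_i$ has $m=\Omega(n_i)$ inner vertices. So for a suitable absolute constant $m_0$, Theorem~\ref{thm:label} gives it an orthogonal labelling by $\Gamma_i$.

Put $t=n^{\varepsilon/2}$, and classify the leaves outside $T_i$ by the coset of $\Gamma_i[t]$ containing the label of their parent. We split them as follows. First give each exceptional $j\neq i$ exactly $(n_j\bmod\lambda\mu)$ leaves at $w$. Then complete each of these sets from the currently largest class, using chunks of $\lambda\mu$ leaves with a common parent. This is possible because that class has at least $n/(2t)$ leaves, which is much larger than $K$.

The number of remaining leaves is divisible by $\lambda$ in total and at every vertex other than $w$, hence also at $w$. Apply Fact~\ref{fact:alias} to chunks of $\lambda$ leaves with a common parent to form the sets for the other $j$. There are more than $t$ of these sets, and they have equal size.

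Each $\fa_{ij}$ now lies in two cosets of $\Gamma_i[t]$, and its multiplicities are divisible by the exponent of $\Gamma_j$. By (\ref{eq:thin}), Lemma~\ref{lem:link} applies with $\tau=n^{\varepsilon/4}$ and $k=\lceil 8/\varepsilon\rceil$. Lemma~\ref{lem:glue} gives the cover.\eop

\subsection{Proof of Theorem~\ref{thm:label}}

Let $V=\Gamma$, and let $D$ and $S$ be copies of $\{\pm x:2x\ne0\}$. The elements of the disjoint union $R$ of these three sets are the {\it resources}, of {\it types} $V$, $D$ and $S$. A labelled vertex uses its label in $V$. A pair uses its difference in $D$ and its shift in $S$. We must use each resource once. A set is {\it $k$-balanced} if it has $2k,k,k$ resources of the three types. The elements of $2\Gamma$ are {\it even}. Note that $4\Gamma=\Gamma$ unless $\Gamma=\Z_n$ with $n$ even.

Most pairs will be {\it reflected pairs}: two vertices whose parents have labels $p,q$ receive labels $p+a$ and $q-a$. This uses
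\begin{equation}\label{eq:reflect}
p+a,\ q-a\in V,\qquad \pm a\in D,\qquad \pm(q-p-a)\in S.
\end{equation}

We shall write down several systems of linear forms. Let $C$ be an absolute constant bounding their numbers of forms and variables and their integer coefficients. Let $\lambda<\mu$ be primes greater than $2C$, so that multiplication by any integer in $[1,2C]$ has bounded kernel in $\Gamma$. Put
$$\rho=n^{-2c},\qquad \zeta=\rho^{2C},\qquad \kappa=\zeta^{2C},\qquad L=\lceil\kappa^{-2C}\rceil .$$
A quantity is {\it negligible} if it is at most $L^{O(1)}n^{0.999}$. The implied constants will not depend on $c$, and we take $c$ so small that all negligible quantities below are $o(n/L^2)$. We omit rounding where it does not matter.

\step{Blocks.} If $\Gamma=\Z_n$, cut $[0,n/2]$ into intervals $I$ of length $n^{0.1}$ (the last may be shorter), and call the sets $I\cup-I$ {\it blocks}. Let $U$ consist of the even integers in $[-n^{0.05},n^{0.05}]$. Otherwise, let $U$ be a subgroup of order $\Theta(n^{0.1})$, and let the blocks be the sets $I\cup-I$ for cosets $I$ of $U$. A translate of a block meets $O(1)$ blocks. A resource belongs to the block of its underlying element.

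For $w\in U$, a {\it $w$-atom} is a set of four resources
$$w+x,\ w-x\in V,\qquad \pm x\in D,\qquad \pm x\in S$$
that lie in one block. These are the resources of a reflected pair with $p=q=w$. For fixed $w$ the $w$-atoms are disjoint. All but $O(n^{0.95})$ resources are {\it regular}, meaning that they lie in a $w$-atom for every $w\in U$.

\step{Preparing the tree.} Root $T$ at a vertex of maximum degree and fix a leaf $z$. To {\it close} a set of vertices, repeatedly add any vertex with at least two children in the set. Each addition reduces the number of components that the set induces, so its size at most doubles.

Let $W_0$ be the closure of the root and the vertices of degree at least $n^{0.99}$. Label $W_0$ from the top down with elements of $U$, giving the root $0$. Suppose that a vertex receives label $v$ and its parent is in $W_0$ with label $w$. Then the root has degree at least $n^{0.99}$. Give the label $w-v$ to a new child of the root which is outside $W_0\cup\{z\}$ and has no child in $W_0$. The two edges form a pair with difference $\pm(v-w)$ and shift $\pm v$. At least $|U|/2$ choices of $v$ have $w-v\in U$, and only $O(n^{0.01})$ choices give an invalid or repeated resource. At the end add these children to $W_0$. We call the $O(n^{0.01})$ labels of $W_0$ {\it anchors}. They are all even.

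Let $W$ be the closure of $W_0$, the vertices of degree at least $\sqrt n$, and the inner vertices whose depth lies in a least popular residue class modulo $L$. Then $|W|=O(n/L)$. The {\it level} of a vertex is its distance to its nearest ancestor in $W$, itself included. All levels are at most $L$.

Let $m\ge n^{1-c}$ be the number of inner vertices. We distinguish two cases.
\begin{itemize}
\item {\it Leaf case:} at least $m/100$ vertices are parents of leaves. We choose one pendant edge at each, and call it a {\it socket}.
\item {\it Path case:} otherwise. Deleting from the core these parents and its own branching vertices removes at most $m/50$ vertices and leaves at most $m/50$ paths. So there are at least $m/100$ disjoint paths with $17$ edges, all of whose vertices have degree $2$ in $T$. These are the {\it sockets}.
\end{itemize}
Discard the sockets that contain a vertex of $W$ or the parent of one. The {\it top} of a socket is its vertex nearest to the root. Sort the sockets by the levels of their tops. Give the first third {\it role 1}, the last third {\it role 2}, and $\kappa n$ of the others {\it role 3}. Let $j^*$ be the largest level of a top of role 1. Let $N_3$ be the number of vertices other than tops in sockets of role 3.

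Some vertices will be labelled one at a time. We call them {\it greedy}. At the outset these are the vertices outside $W_0$ which lie in $W$ or have a child in $W$. In the leaf case, if there are vertices of even degree outside $W$, we also make one of largest level greedy. Now take the children of $W_0$ that are outside $W_0\cup\{z\}$ and not greedy. Group them by parent, keeping the tops of each role in a group of their own. The resulting $O(n^{0.01})$ sets are the {\it star batches}. Let $\sigma$ be their total size.

\step{The random colouring.} Each block independently picks a star batch $B$ with probability $|B|/\sigma$, and takes as its {\it atoms} its $w$-atoms, where $w$ is the label of the parent of $B$. (If $\sigma=0$, use $w=0$.) Each atom then gets an independent uniform colour from $\{1,\dots,n\}$.

The {\it class of $B$} is the union of the atoms of colour at most $\sigma$ in blocks that picked $B$. An {\it interval class} is the union of the atoms with colours in a given subinterval of $(\sigma,n]$. A {\it class} is a union of at most $n^{0.1}$ sets of these two sorts. Its {\it density} is the probability that it contains a given regular resource. Thus the class of $B$ has density $|B|/n$.

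A {\it form} is an expression $a_0+\sum a_it_i$ with $a_0\in\Gamma$, integers $a_i$, and variables $t_i$ ranging over $\Gamma$. A {\it pattern} is a list of non-constant forms, bounded by $C$ as above, each with a type. Forms of the same type must be distinct, and for types $D$ and $S$ they must be distinct up to sign. Some forms of type $V$ may be marked as {\it terminals}. If $p$ is a terminal and $w$ is an anchor, the list must not contain $2w-p$ with type $V$, or $\pm(p-w)$ with type $D$ or $S$.

\begin{lem}\label{lem:random}
With high probability the following hold, for all interval classes $K$ and all classes $P$ disjoint from $K$.
\begin{itemize}
\item[(a)] Every class of density $\pi$ differs from a $(\pi n/2)$-balanced set in $O(n^{0.95})$ resources.
\item[(b)] Let $K$ and $P$ have density at least $\pi\ge\kappa/2$, and forbid any $\pi^{3C/2}n$ resources. Every pattern can be evaluated so as to give distinct resources that are not forbidden, with the terminals in $P$ and the others in $K$. (If there are no terminals, $P$ is not needed.)
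\item[(c)] Let $k\ge n/L^2$ and let $K$ have density $2k/n$. Take $2k$ vertices with labelled parents, such that each block contains the parent's label for at most $2n^{0.99}$ of them. Then all but a negligible number of these vertices can be labelled in reflected pairs, using distinct resources of $K$.
\item[(d)] Let $k\ge n/L^2$, let $K$ have density $6k/n$, and let $P$ have density at least $8k/n$. Let $X$ be any $k$-balanced set disjoint from $K\cup P$. Then there are reflected pairs with distinct parent labels in $P$ which use distinct resources of $K\cup X$, and which miss only a negligible part of $K\cup X$.
\end{itemize}
\end{lem}

Fix such a colouring. Let $A$ and $Z$ be disjoint interval classes of densities $\rho$ and $\zeta$, taken at the start of $(\sigma,n]$. The resources already used on $W_0$ are removed from $Z$ and are always forbidden. Any pair supplied by an atom, by (c) or by (d) that contains one of them is discarded.

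\step{Gadgets.} In the leaf case a {\it piece} is a pendant edge whose parent has a fixed label. This label is a terminal, and we do not count it among the resources used by the piece. In the path case a piece is a path with one or three edges whose ends have fixed labels; these labels do count as used. A {\it gadget} is a set of disjoint pieces. A {\it state} of a gadget labels its other vertices and pairs all of its edges.

The simplest gadget is the {\it hook}, whose states are indexed by $a\in\Gamma$. In the leaf case it is the reflected pair (\ref{eq:reflect}) with terminals $p,q$. In the path case it consists of the path $p,\,p+a,\,q+a,\,q$ and the edge $\{p-s,q-s\}$. Here the outer edges of the path form one pair and the other two edges form another. The resources that depend on $a$ are then
$$p+a,\ q+a\in V,\qquad\pm a\in D,\qquad\pm(s+a)\in S.$$
In either case four resources {\it move} with $a$, and they include every type. Given a resource $r$ which is not an anchor, we can solve for $a$ so that a moving resource equals $r$. All other resources and terminals of the hook then form a pattern in $p,q$ (and $s$).

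For a multiset of resources, write $\Sigma_V,\Sigma_D,\Sigma_S$ for the sums of its elements of each type. The last two are well defined modulo $2\Gamma$. Put
$$\iota=\begin{cases}\Sigma_V+2\Sigma_D+2\Sigma_S \bmod 4\Gamma&\mbox{in the leaf case,}\\
(\Sigma_V+2\Sigma_D\bmod4\Gamma,\ \ \Sigma_D+\Sigma_S\bmod 2\Gamma)&\mbox{in the path case.}\end{cases}$$

\begin{lem}\label{lem:absorb}
Let $Y_0\subseteq Z$, and forbid a negligible set of resources. In the leaf case let $P$ be a class of density at least $\rho$, disjoint from $A$. There are a set $A_0\subseteq A$ and a gadget, both of size $O(\zeta n)$, with the following property. For every $Y\subseteq Z$ that has as many resources of each type as $Y_0$ and satisfies $\iota(Y)=\iota(Y_0)$, some state uses exactly the resources of $A_0\cup Y$, once each. The terminals are distinct and lie in $P$. No terminal and no element of $A_0$ is forbidden.
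\end{lem}

We call this gadget the {\it absorber}. We take $Y_0$ to be $Z$ minus a $k$-balanced set, where $2k=N_3-n/L$. Lemmas~\ref{lem:random} and~\ref{lem:absorb} are proved in the next two subsections.

\step{Gaps.} In the path case, a {\it gap} is a subpath of a socket with $2j+1\ge7$ edges, with labelled ends $p,p'$ and unlabelled interior. Its {\it parity} is that of $p'-p$. We fill it by walking from $p$ with steps
\begin{equation}\label{eq:gap}
a_1,\,e,\,a_1,\,a_2,\,a_2,\,\dots,\,a_j,\,a_j,\qquad\mbox{where } e=p'-p-2\textstyle\sum_i a_i .
\end{equation}
Equal steps are paired, with shifts $a_1+e,a_2,\dots,a_j$. The forms arising here are a pattern in the $a_i$. Only $e$ has a linear part proportional to $\sum a_i$. We have two ways to pair the step $e$.
\begin{itemize}
\item[(G1)] Two gaps of the same parity can be filled together. If the second has variables $b_i$, impose $\sum b_i=\sum a_i+h$, with the constant $h$ chosen to make the two steps $e$ equal. Their shift is $b_1-a_1$ plus a constant. Eliminating one $b_i$ leaves a pattern.
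\item[(G2)] One gap can be filled together with the leaf $z$. If the parent of $z$ has label $q$, give $z$ the label $q+e$. The shift is $q-p-a_1$, and again we have a pattern.
\end{itemize}
In (G2) we can prescribe the value of $\iota$ on the resources used. Indeed, $a_1$ has an odd coefficient in $\Sigma_D+\Sigma_S$, while $a_j$ has an even coefficient there and an odd one in $\Sigma_V+2\Sigma_D$. So it suffices to fix the variables modulo $4\Gamma$. Here and below this is done by substituting $4t+t_0$ for a variable $t$, which turns a pattern into a pattern.

\medskip
We now label $T$. A greedy vertex will have at most two labelled neighbours when its turn comes. By Lemma~\ref{lem:random}(b) we choose its label, and the differences of the edges to these neighbours, among the unused resources of $Z$. Those edges become {\it pending}: they will get partners in Step 3. There will be $O(n/L)$ greedy vertices in all, so the lemma always applies.

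\step{Step 1: Level $0$.} Label $W\setminus W_0$ greedily from the top down. Put its vertices of degree at least $\sqrt n$ in different blocks; this forbids only $O(n^{0.6})$ labels. As a result, the hypothesis on blocks in Lemma~\ref{lem:random}(c) will hold for any vertices whose parents are outside $W_0$.

In the path case, label the bottom vertex of each socket of role 3 from $Z$. Also choose the absorber now, and place each of its pieces in its own socket of role 1, below a gap of $7$ edges starting at the top.

The following vertices are {\it withheld} from Step 2. In both cases, we withhold the vertices other than tops in sockets of role 3. In the path case we also withhold $z$ and the pieces and gap interiors just described. In the leaf case we also withhold the leaves of the sockets of role 1, and we make $z$ greedy if it is a child of $W_0$.

\step{Step 2: Levels $1,\dots,L$.} We treat the levels in order. Each star batch is labelled in pairs by the atoms of its class. By Lemma~\ref{lem:random}(a), a negligible number of vertices and resources remain from all star batches together.

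The other vertices of the level that are neither greedy nor withheld form four {\it ordinary batches}: the tops of each role, and the rest. To an ordinary batch of size at least $2n/L^2$ we assign as many new consecutive colours as it has vertices, and we apply Lemma~\ref{lem:random}(c). The vertices of smaller batches, and those left over, become greedy. The greedy vertices of a level are labelled last. Consequently, for each role, the tops are labelled almost exactly by the $V$-resources of a class: all but $O(n/L)$ tops have labels in the class, and only a negligible number of its $V$-resources are not labels of such tops. The last statement also holds level by level.

In the leaf case, unless all vertices of even degree lie in $W_0$, the last of them to be labelled is greedy. We choose the parity of its label. Since anchors are even, in either event our labelling $f$ satisfies
\begin{equation}\label{eq:parity}
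\sum_v(\deg v-1)f(v)\in2\Gamma .
\end{equation}

We pause after level $j^*$. In the leaf case we choose the absorber now, with its terminals among the labels of tops of role 1, so that its pieces are sockets. The leaves of the unused sockets of role 1 will form one more ordinary batch after level $L$. In the path case we fill all but at most two of the gaps above the absorber, using (G1) and Lemma~\ref{lem:random}(b) inside $A\setminus A_0$.

Let $X$ be the set of unused resources in $A\setminus A_0$. The absorber and these gaps have as many new vertices as edges, and $A$ and $Y_0$ are balanced up to negligible error. Hence so is $X$.

At each later level we first use up part of $X$. Let $P$ be the class that labelled the tops of role 2 on the previous level. Take $k$ as large as $P$ and the untreated part of $X$ allow in Lemma~\ref{lem:random}(d). If $k\ge n/L^2$, apply that statement with $6k$ new colours to label children of these tops in their sockets, discarding pairs whose parent labels do not belong to tops. Children that remain join the ordinary batch. There are $\Omega(n^{1-c})$ tops of role 2, all on levels at least $j^*$, and $|X|=O(n^{1-2c})$. So all but $O(n/L^2)$ resources of $X$ get used.

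We check the supply of colours. Let $N$ be the number of vertices handed to Lemma~\ref{lem:random}(c) and (d), and let $X_V=X\cap V$. Up to negligible error, the absorber and its gaps take $(\rho n-|X_V|)+(\zeta n-N_3+n/L)$ vertices. The star batches take $\sigma$ and the sockets of role 3 take $N_3$. The remaining vertices number $N_0=O(n/L)$. So the demand for colours is
$$N-|X_V|+O(n/L^2)=(n-\sigma-\rho n-\zeta n)-n/L-N_0+O(n/L^2).$$
Thus the colours suffice, and $O(n/L)$ of them are left. After Step 2 there are $O(n/L)$ pending edges, and $O(n/L)$ unused resources outside $Z\cup A_0$.

\step{Step 3: The sockets of role 3.} By Lemma~\ref{lem:random}(b) we choose the following, taking all further resources from $Z$.
\begin{itemize}
\item For each unused resource outside $Z\cup A_0$, a hook that uses it.
\item For each pending edge $\{v,w\}$, a partner $\{p,p+w-v\}$, with shift $\pm(p-v)$. We name the ends so that $v$ is not an anchor, which makes these forms a pattern.
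\item If $n$ is even, a special edge $\{x,x+n/2\}$.
\end{itemize}

In the leaf case the terminals, including $p$ and $x$ above, are taken among the labels of tops of role 3. Their class has density at least $\kappa/2$, and only $O(n/L)$ resources need to be forbidden. By (\ref{eq:parity}) we can choose the parity of $x$ so that
\begin{equation}\label{eq:x}
2x\equiv\sum_v(\deg v-1)f(v)\pmod{4\Gamma}.
\end{equation}
All edges other than the special edge and the unused sockets of role 3 are now paired or lie in the absorber. So the number of unused sockets is even. Label their leaves in reflected pairs inside $Z$. This is possible since (\ref{eq:reflect}) is a pattern in $a$ and only $O(\kappa n)$ resources of $Z$ are ever used.

In the path case, place each new piece in its own socket of role 3, starting $7$ edges below the top. What remains of the sockets consists of gaps. The edges in gaps and the edge at $z$ are even in number, by the same count, so the number of gaps is odd. Fill all but one by (G1) and the last by (G2), inside $Z$. In the last step arrange that the set $Y$ of unused resources of $Z$ has $\iota(Y)=\iota(Y_0)$.

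\step{Step 4: Absorption.} Everything outside the absorber is now labelled, and the unused resources are $A_0\cup Y$ for some $Y\subseteq Z$. Put the absorber for a moment in the state that uses $A_0\cup Y_0$. This gives a labelling $f$ of $T$, possibly with repetitions, whose multiset of resources is $R-Y+Y_0$. It has $n$ vertices and $\lfloor(n-1)/2\rfloor$ pairs. So $Y$ and $Y_0$ have equally many resources of each type.

It remains to verify $\iota(Y)=\iota(Y_0)$ in the leaf case with $n$ even. The four endpoints of a pair with difference $d$ and shift $s$ sum to $2d+2s$ modulo $4\Gamma$. Therefore
$$\sum_v\deg(v)f(v)\equiv2\Sigma_D+2\Sigma_S+2x+n/2\pmod{4\Gamma}.$$
Since $2\Sigma_D+2\Sigma_S$ equals its own negative modulo $4\Gamma$, (\ref{eq:x}) gives
$$\iota(R-Y+Y_0)\equiv-\sum_v(\deg v-1)f(v)+2x+n/2\equiv n/2\equiv\iota(R).$$
Hence $\iota(Y)=\iota(Y_0)$. By Lemma~\ref{lem:absorb} the absorber has a state that uses $A_0\cup Y$. With this state every resource is used exactly once.\eop

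\subsection{Proof of Lemma~\ref{lem:random}}

Consider a random tuple of $O(1)$ elements of $\Gamma$, each with a type and each taking any given value with probability $O(1/n)$. For a fixed colouring, let $F$ be the probability that they are resources in prescribed classes. Changing all the choices in a block of size $b$ changes $F$ by $O(b/n)$. By McDiarmid's inequality~\cite{McD},
\begin{equation}\label{eq:conc}
|F-\E F|\le n^{-0.1}
\end{equation}
fails with probability $\exp(-\Omega(n^{0.7}))$. There are $\exp(O(n^{0.1}\log n))$ classes, and we need only $n^{O(1)}$ distributions of tuples. So we may assume (\ref{eq:conc}) for all of them. Part (a) follows at once.

\step{Part (b).} Evaluate the pattern at a uniformly random point. With probability $1-O(n^{-0.05})$ the values are regular and distinct, and no terminal lies in a $w$-atom with a non-terminal for any anchor $w$. Fix such a point. Given the batches picked by the blocks, the atoms are coloured independently. So the conditional probability that all values land in their classes is at least the product of the individual conditional probabilities. Averaging in each block, Jensen's inequality gives a probability of at least $\pi^C$.

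By (\ref{eq:conc}), at least a fraction $\pi^C/2$ of all points give distinct resources in the right classes. Only a fraction $O(\pi^{3C/2})$ meet a forbidden resource.

\step{Parts (c) and (d).} We use the following result.

\begin{thm}[Molloy and Reed~\cite{MR}]
Fix $h$. An $h$-uniform hypergraph with maximum degree at most $\Delta$ and maximum codegree at most $\alpha\Delta$, where $\alpha\le1/2$, has chromatic index at most $(1+O(\alpha^{1/h}\log^4(1/\alpha)))\Delta$.
\end{thm}

Suppose that a hypergraph with edges of size at most $6$ has edge weights such that each vertex has total weight, or {\it load}, at most $1$. Suppose also that the edges containing any two given vertices weigh at most $\alpha$. Then it has a matching of size at least $1-O(\alpha^{1/8})$ times the total weight. To see this, replace each edge of weight $w$ by $\lfloor\Delta w\rfloor$ copies, pad each copy to size $7$ with new vertices, and take a largest colour class as $\Delta\to\infty$.

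In (c), a {\it task} is an ordered pair of distinct given vertices. Choose a task uniformly, choose $a$ uniformly, and let $r_1,\dots,r_4$ be the four elements in (\ref{eq:reflect}).

In (d), a task is a resource $r\in X$, and we treat each type separately. Choose $r$ uniformly within its type and choose $p,q$ uniformly. Solve for $a$ so that (\ref{eq:reflect}) uses $r$. Let $r_1,\dots,r_5$ be $p$, $q$ and the other three elements of (\ref{eq:reflect}).

Put $\eta=L^{O(1)}n^{-0.01}$. In both settings:
\begin{itemize}
\item[(i)] given the task, each $r_i$ is uniform on $\Gamma$;
\item[(ii)] given $r_i$, any other $r_j$ lies in any given block with probability at most $\eta$.
\end{itemize}
In (c), property (ii) holds because $r_j$ differs from $\pm r_i$ by one of $\pm p,\pm q,\pm p\pm q$, and the parent labels are spread over the blocks. In (d), either $r_i,r_j$ are independent or $r_j=\pm r_i\pm r$.

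Let $K_i$ be the class in which $r_i$ should lie, and let $\pi_i\ge L^{-2}$ be its density. Put
$$\omega=\prod_j\frac{{\bf 1}[r_j\in K_j]}{\pi_j},\qquad\omega_i=\prod_{j\ne i}\frac{{\bf 1}[r_j\in K_j]}{\pi_j}.$$
If the $r_j$ are regular and lie in different blocks, then $\omega$ has mean $1$ over the colouring. By (ii) and (\ref{eq:conc}), applied to each task, the conditional mean of $\omega$ given the task therefore differs from $1$ by at most $\eta$ on average.

Let $g_i(y)$ be the mean of $\omega_i$ given $r_i=y$. In the same way, $g_i$ has average $1\pm\eta$. The average of $g_i^2$ is the mean of $\omega_i\omega_i'$ for two samples that share a uniform value of $r_i$ and are otherwise independent. Apply (\ref{eq:conc}) to each pair of tasks. By (ii), the other elements of the two samples are regular and in different blocks except with probability $\eta$. So $g_i^2$ also has average $1\pm\eta$, and $|g_i-1|$ has average $O(\sqrt\eta)$. The tasks may depend on the colouring, since (\ref{eq:conc}) was assumed for all possible tasks and pairs of tasks.

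Now form a hypergraph whose edges are the outcomes. In (c) an edge consists of two tree vertices and four resources. In (d) it consists of two parent labels and four resources. Give an outcome its probability times $\omega$ times $k$ as weight, using $2k$ in place of $k$ for tasks of type $V$ in (d). Outcomes with a repeated resource have negligible total weight by (ii), and we delete them.

Up to a negligible total deviation, each tree vertex and each resource of $X$ has load $1$. The same holds for each resource of $K$. Its load is $2k/(\pi n)$ in (c) and $6k/(\pi n)$ in (d), where $\pi$ is the density of $K$; for types $D$ and $S$ recall that a resource has two representatives. The parent labels in (d) have load at most $1$ up to negligible total excess. Reducing weights to remove all excess load loses negligible weight. By (i) and (ii), any two vertices share weight at most $\eta$.

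Hence there is a matching of size $k$ in (c), and $4k$ in (d), up to negligible error. By part (a) it uses all but a negligible number of the available resources.\eop

\subsection{Proof of Lemma~\ref{lem:absorb}}

We first build gadgets whose labels are forms. A gadget {\it from $X$ to $X'$} has two states, which use $X\cup E$ and $X'\cup E$ for a common set $E$. The forms in $E$ and the terminals are {\it auxiliary}. The gadget is {\it clean} if each auxiliary form involves a new variable, private to this gadget, and the auxiliary forms have distinct linear parts up to sign. We allow one exception to the last condition: in the path case a difference and a shift may be the same form. When clean gadgets are combined, their auxiliary forms cannot coincide with each other or with forms in older variables. A resource that one gadget releases and another takes becomes auxiliary in the combination.

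\step{Basic moves.} Let $h=3$ in the leaf case and $h=4$ in the path case. Take {\it tokens} $t_1,t_2\in V$, $t_3\in D$ and, in the path case, $t_4\in S$. The gadget $B(t_1,\dots,t_h)$ has the paired edges $\{t_1-t_3,t_1\}$ and $\{t_2-t_3,t_2\}$. In the leaf case $t_1,t_2$ are leaves. In the path case we add the edge $\{t_1,t_2\}$, paired with a separate piece $\{t_1-t_4,t_2-t_4\}$. All resources and terminals other than the tokens are differences $t_i-t_j$. So adding $\alpha$ to every token gives a second state, and $B$ is a gadget from $\{t_i\}$ to $\{t_i+\alpha\}$.

In the leaf case we also use a gadget $B'$ with terminals $w-s$ and $w+\alpha$. The first has the leaf $w-s+\alpha$. The second has the leaf $w$ in one state and $w+2\alpha$ in the other. The difference is $\alpha$ in both states, and the shifts are $s$ and $s+\alpha$. So $B'$ goes from $\{w,s\}$ to $\{w+2\alpha,s+\alpha\}$, with $w\in V$ and $s\in S$. Both $B$ and $B'$ preserve $\iota$.

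\step{Transfers.} Suppose that $x,y,\alpha,x+\alpha,y+\alpha$ are non-constant forms. For each type that occurs among the tokens of $B$, there is a clean gadget from $\{x,y+\alpha\}$ to $\{x+\alpha,y\}$ in that type.

Take a Latin square of order $h$ and put a new variable in each cell, with the symbol of the cell specifying a token of $B$. Each row and each column then defines a copy of $B$. Let the rows go from $t$ to $t+\alpha$ and the columns from $t+\alpha$ to $t$, so that the changes cancel in every cell. In one cell of the required type, use $x$ for the row and $y$ for the column in place of the variable. This gives the required change. The auxiliary forms are $t$ and $t+\alpha$ for the other cells, and differences of two entries in a line. Two cells share at most one line, so the gadget is clean.

\step{Switchers.} Put $j=4$ for type $V$, and $j=2$ for types $D$ and $S$. We claim that if $x,\beta,x+j\beta$ are non-constant, then there is a clean gadget from $\{x\}$ to $\{x+j\beta\}$. We call it a {\it switcher}.

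We go through the three cases below in order. In each we first take $x,\beta$ to be independent variables, and find a gadget which is clean except that one auxiliary form involves no new variable.
\begin{itemize}
\item {\it Type $D$, and type $S$ in the path case.} Use the transfer with $y=-\beta$ and $\alpha=2\beta$. Then $y$ and $y+\alpha$ are the same resource. The exceptional form is $\beta$.
\item {\it Type $V$.} With new variables $w,d$ (and $s$), move $B(x,w,d)$, or $B(x,w,d,s)$, by $2\beta$. Undo the changes in $d$ and $s$ by switchers. Add the transfer from $\{x+2\beta,w+2\beta\}$ to $\{x+4\beta,w\}$. The exceptional form is $x+2\beta$.
\item {\it Type $S$ in the leaf case.} Use $B'$ with $s=x$, $\alpha=2\beta$ and a new variable $w$. Undo the change from $w$ to $w+4\beta$ by a switcher. The exceptional form is $2\beta$.
\end{itemize}
To obtain a clean gadget, take a new variable $\gamma$ and go from $x$ to $x+j\gamma$ and then to $x+j\beta$. This substitutes $(x,\gamma)$ and $(x+j\gamma,\beta-\gamma)$ for $(x,\beta)$. In each substitution the two linear parts are independent over $\mathbb Q$, so distinct forms stay distinct. The two exceptional forms and the intermediate form are, in the three cases,
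$$\gamma,\ \beta-\gamma,\ x+2\gamma;\qquad x+2\gamma,\ x+2\beta+2\gamma,\ x+4\gamma;\qquad 2\gamma,\ 2\beta-2\gamma,\ x+2\gamma.$$
They involve $\gamma$ and have distinct linear parts up to sign. This proves the claim.

\step{Selectors.} Two resources have the same {\it kind} if they have the same type and have representatives congruent modulo $4\Gamma$. Let $r_1,\dots,r_k$, with $k\le100$, be distinct resources of one kind, none an anchor. We build a gadget with $k$ states, such that state $i$ uses $r_i$ and a set of auxiliary forms independent of $i$.

Take a hook, and let its $i$-th state use $r_i$. Consider one of its other three moving resources, and let $x_i$ be its form in state $i$. Choosing congruent representatives of the $r_i$, we have that the $x_i$ differ by nonzero constants in $4\Gamma$. Put $y=x_1+4\beta$ with $\beta$ new, and add a switcher between $x_i$ and $y$ for each $i$. In state $i$ the $i$-th switcher uses $y$, and every other switcher uses its own $x_{i'}$. Together with the hook, they use each of $x_1,\dots,x_k,y$ once. Do this for all three moving resources. Since the switchers are clean, the auxiliary forms are a pattern.

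\step{Correcting the kinds.} For a set $Y$ of resources, let $[Y]$ be the vector counting its elements of each kind. Let $\Lambda$ be the lattice of integer vectors indexed by kinds whose entries sum to zero on each type. Then $\iota$ is a homomorphism on $\Lambda$. Fixing the variables of $B$, or in the leaf case of $B'$, modulo $4\Gamma$ gives a gadget from some $X$ to some $X'$ with a definite vector $[X']-[X]$. These vectors form a symmetric set. We claim that they generate the kernel of $\iota$.

For $n$ odd, $\Lambda=0$. Otherwise put $g=\gcd(n,4)$. The lattice $\Lambda$ is generated by the vectors $u_x,\delta_x,\theta_x$ which record replacing $x$ by $x+1$ in $V,D,S$ respectively. Work modulo the gadget vectors, and take $\alpha\equiv1$. The move $B$ gives $u_v+u_w+\delta_d=0$ in the leaf case, and $u_v+u_w+\delta_d+\theta_s=0$ in the path case, for all $v,w,d,s$. In the leaf case $B'$ gives $u_w+u_{w+1}+\theta_s=0$. So $u,\delta,\theta$ do not depend on their subscripts. Going around $\Gamma/4\Gamma$ gives $gu=0$, and $\theta_0=-\theta_{-1}$ gives $2\theta=0$. The quotient is thus generated by $u$ in the leaf case, and by $u,\theta$ in the path case. It has order at most $g$, respectively $2g$. As $\iota$ maps it onto a group of that order, the claim follows.

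In particular, for each $Y$ as in the lemma, $[Y]-[Y_0]$ is a sum of $O(\zeta n)$ gadget vectors. By Lemma~\ref{lem:random}(b), choose $O(\zeta n)$ disjoint gadgets for each vector, with all resources of both states in $A$. Let $M$ be the set of resources that these gadgets use in only one state. Let $M_0\subseteq M$ be the part left unused when all are in their first state. For each $Y$ we can choose their states so that the unused part $M_Y$ of $M$ satisfies
\begin{equation}\label{eq:kinds}
[Y\cup M_Y]=[Y_0\cup M_0].
\end{equation}

\step{The absorber.} We use the following lemma.

\begin{lem}[Montgomery~\cite{Mo}]
For all large $t$ there is a bipartite graph of maximum degree at most $100$ with parts $Q$ and $Q_1\cup Q_2$, where $|Q|=3t$ and $|Q_1|=|Q_2|=2t$, such that $Q$ has a perfect matching to $Q_1\cup Q'$ for every $t$-element set $Q'\subseteq Q_2$.
\end{lem}

Fix a kind. Let $F$ be the set of resources of this kind in $Z\cup M$, and let $b$ be their number in $Y_0\cup M_0$. Apply the lemma with $t=|Z\cup M|$. Identify $Q_1$ with new resources of this kind in $A$. Let $Q_2$ consist of $F$, another $t-b$ new resources of this kind in $A$, and $t+b-|F|$ dummy vertices. For each vertex of $Q$ take a selector for its neighbours that are not dummies. For any $b$ elements of $F$, the lemma gives states of these selectors which pick up exactly those $b$ elements and all the new resources.

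Do this for every kind. The new resources, and the auxiliary resources and terminals of the selectors, are chosen one after another by Lemma~\ref{lem:random}(b). This is possible because only $O(\zeta n)=o(\rho^{3C/2}n)$ resources are ever forbidden. Let $A_0$ consist of all resources chosen in $A$ during this proof. Given $Y$, first set the correcting gadgets so that (\ref{eq:kinds}) holds, and then set the selectors to pick up $Y\cup M_Y$. The resulting state uses exactly $A_0\cup Y$.\eop

\begin{thebibliography}{99}
\bibitem{BCMP} J. Balogh, B. Csaba, R. R. Martin, A. Pluh\'ar, On the path separation number of graphs, Discrete Appl. Math. 213 (2016) 26--33.
\bibitem{BBDNS} M. Bonamy, F. Botler, F. Dross, T. Naia, J. Skokan, Separating the edges of a graph by a linear number of paths, Adv. Comb. 2023:6.
\bibitem{CNY} D. W. Cranston, J. Noyman, G. Yu, Separating path systems of size at most $7.75n$, arXiv:2610.07488.
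\bibitem{EGG} R. El-Shanawany, H.-D. O. F. Gronau, M. Gr\"uttm\"uller, Orthogonal double covers of $K_{n,n}$ by small graphs, Discrete Appl. Math. 138 (2004) 47--63.
\bibitem{FKKLN} V. Falgas-Ravry, T. Kittipassorn, D. Kor\'andi, S. Letzter, B. Narayanan, Separating path systems, J. Comb. 5 (2014) 335--354.
\bibitem{FMS} C. G. Fernandes, G. O. Mota, N. Sanhueza-Matamala, Separating path systems in complete graphs, Random Structures Algorithms 66 (2025) e70006.
\bibitem{survey} H.-D. O. F. Gronau, M. Gr\"uttm\"uller, S. Hartmann, U. Leck, V. Leck, On orthogonal double covers of graphs, Des. Codes Cryptogr. 27 (2002) 49--91.
\bibitem{GMR} H.-D. O. F. Gronau, R. C. Mullin, A. Rosa, Orthogonal double covers of complete graphs by trees, Graphs Combin. 13 (1997) 251--262.
\bibitem{HN} J. D. Horton, G. M. Nonay, Self-orthogonal Hamilton path decompositions, Discrete Math. 97 (1991) 251--264.
\bibitem{KS} G. Kontogeorgiou, M. Stein, Exact upper bounds for the minimum sizes of strong and weak separating path systems of cliques, arXiv:2403.08210.
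\bibitem{Kr} M. Krivelevich, Embedding spanning trees in random graphs, SIAM J. Discrete Math. 24 (2010) 1495--1500.
\bibitem{LL} U. Leck, V. Leck, On orthogonal double covers by trees, J. Combin. Des. 5 (1997) 433--441.
\bibitem{McD} C. McDiarmid, On the method of bounded differences, in: Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.
\bibitem{MR} M. Molloy, B. Reed, Near-optimal list colorings, Random Structures Algorithms 17 (2000) 376--402.
\bibitem{Mo} R. Montgomery, Spanning trees in random graphs, Adv. Math. 356 (2019) 106793.
\bibitem{MPS} R. Montgomery, A. Pokrovskiy, B. Sudakov, Embedding rainbow trees with applications to graph labelling and decomposition, J. Eur. Math. Soc. 22 (2020) 3101--3132.
\bibitem{Ringel} R. Montgomery, A. Pokrovskiy, B. Sudakov, A proof of Ringel's conjecture, Geom. Funct. Anal. 31 (2021) 663--720.
\bibitem{MP1} A. M\"uyesser, A. Pokrovskiy, A random Hall--Paige conjecture, Invent. Math. 240 (2025).
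\bibitem{MP2} A. M\"uyesser, A. Pokrovskiy, On the Graham--Sloane harmonious labelling conjecture, arXiv:2509.05280.
\bibitem{Wa} A. J. Walker, An efficient method for generating discrete random variables with general distributions, ACM Trans. Math. Software 3 (1977) 253--256.
\end{thebibliography}

\end{document}
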